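\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}
\newcommand{\bbf}{\mathbf f}
\newcommand{\be}{\mathbf e}
\newcommand{\tc}{\mathtt c}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Time-periodic oscillations of deep-water gravity--capillary\\ Stokes waves of arbitrary amplitude}
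\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Lyapunov center theorem for periodic traveling water waves with surface tension in infinite depth, with no restriction on their amplitude. Fix the surface tension outside a countable set, and continue the branch of Stokes waves analytically for as long as the free surface does not touch itself. For almost every wave on the branch, every nonzero purely imaginary Bloch eigenvalue with rational Floquet exponent generates a Cantor family of smooth unsteady solutions of the full Euler equations, periodic in time in the frame of the wave. Infinitely many such families also issue from almost every Crapper wave, including the overhanging ones. Earlier constructions of time-periodic unsteady water waves were confined to a neighborhood of the flat surface.
\end{abstract}

\tableofcontents

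\section{Introduction}

Periodic traveling waves on deep water have been studied since Stokes \cite{St}. They exist far from the state of rest. For pure capillary waves, Crapper \cite{Cr} wrote down a family whose steepest members overhang, and large gravity--capillary waves are obtained by continuation \cite{AAW,ASW}. Much less is known about the motions that take place near these waves.

For small waves the linear theory is well developed. The instability found by Benjamin and Feir \cite{BF} was proved by Bridges--Mielke \cite{BrM} and Nguyen--Strauss \cite{NS}, and the unstable spectrum was described in \cite{BMV,BCMV}. Surface tension was included in \cite{HY,SW,HM} in finite depth. In deep water, Hsiao--Wang \cite{HW} determined the four Bloch eigenvalues near the origin.

One computes this spectrum in order to predict the nonlinear dynamics. On the unstable side, Chen--Su \cite{CS} proved the nonlinear instability of small gravity waves, and Shatah--Zeng \cite{SZ} studied invariant manifolds for waves with surface tension. With surface tension, however, all but finitely many eigenvalues at each Floquet exponent are purely imaginary. They predict oscillations of the wave that go on forever. For an ordinary differential equation, such a prediction is confirmed by Lyapunov's center theorem. For water waves one meets small divisors in a quasi-linear equation.

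This difficulty has been overcome near the flat surface. Standing waves were constructed by Plotnikov--Toland \cite{PT}, Iooss--Plotnikov--Toland \cite{IPT} and, with surface tension, Alazard--Baldi \cite{AB}. Quasi-periodic solutions were obtained in \cite{BM,BBHM,BFM,FG}; see the survey \cite{Be}. All these solutions are small, and the proofs use the explicit linear frequencies. Large time-periodic waves have been computed numerically \cite{Wi}. To our knowledge, no unsteady time-periodic irrotational wave of large amplitude has been proved to exist.

In this paper we construct such waves. We show that the purely imaginary spectrum of a Stokes wave of any amplitude is realized by exact solutions.

\paragraph{Oscillations of Stokes waves.}
We consider two-dimensional irrotational flow of infinite depth, with gravity $g$ and surface tension $\kappa>0$. A \emph{Stokes branch} is an analytic curve of symmetric $2\pi$-periodic traveling waves, indexed by $\e$ in an open interval $I\ni0$, which bifurcates from the flat surface at $\e=0$ (Definition \ref{def:branch}). The parameter $\e$ need not be small. The surfaces must not touch themselves, but they need not be graphs.

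In the frame of the wave, a nearby state is described by a pair $u=(u_1,u_2)$, which measures the normal displacement of the surface and the change in the trace of the potential; see \eqref{u}. Let $u_t=\mathcal L_\e u$ be the linearized system. The nonzero eigenvalues of $\mathcal L_\e$ on $2\pi N$-periodic functions are its nonzero Bloch eigenvalues with Floquet exponents $\mu\in\frac1N\Z$.

\begin{definition}\label{def:family}
An eigenvalue $i\omega\in i\R\setminus\{0\}$ of $\mathcal L_\e$ on $2\pi N$-periodic functions \emph{generates a Lyapunov family} if it has an eigenfunction $\bbf$ with the following property. For every $m$ there are $C>0$ and a set $\mathcal R\subset(0,1)$ with
\[
|(0,r_1)\setminus\mathcal R|=o(r_1^5)\qquad\text{as }r_1\to0,
\]
such that for each $r\in\mathcal R$ the Euler equations have a $C^\infty$ solution $u$, of period $2\pi N$ in space and $2\pi/|\omega_r|$ in time, satisfying
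\[
\sup_{t\in\R}\big\|u(t)-r\Re(e^{i\omega_rt}\bbf)\big\|_{H^m}\le Cr^2,\qquad|\omega_r-\omega|\le Cr^2 .
\]
\end{definition}

\begin{theorem}[Gravity--capillary waves]\label{thm:main}
Let $g=1$, let $\kappa>0$ be transcendental, and consider any Stokes branch. For almost every $\e\in I$ and every $N\ge1$, the operator $\mathcal L_\e$ on $2\pi N$-periodic functions has infinitely many nonzero purely imaginary eigenvalues. Each of them is simple and generates a Lyapunov family.
\end{theorem}

For $g=0$ and $\kappa=1$, Crapper's waves form an explicit Stokes branch. In conformal coordinates,
\begin{equation}\label{crapper}
z=\alpha+\frac{4iAe^{-i\alpha}}{1-Ae^{-i\alpha}},\qquad c^2=\frac{1-A^2}{1+A^2},\qquad|A|<A_*=0.454\ldots
\end{equation}
The surface overhangs when $|A|>\sqrt2-1$, and it touches itself at $|A|=A_*$.

\begin{theorem}[Capillary waves]\label{thm:crapper}
For almost every $A\in(-A_*,A_*)$, infinitely many eigenvalues of the linearization at the wave \eqref{crapper}, on $2\pi$-periodic functions, generate Lyapunov families.
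\end{theorem}

\begin{corollary}\label{cor}
Every wave on the branches of Theorems \ref{thm:main} and \ref{thm:crapper} is a limit, in every $C^m$ norm, of smooth global solutions that are time-periodic in a moving frame and are not traveling waves. In particular, there are unsteady time-periodic capillary waves whose surface overhangs at all times.
\end{corollary}

We add four comments.
\begin{enumerate}
\item {\sc The Benjamin--Feir spectrum.} Theorem \ref{thm:main} does not require the wave to be stable. At small amplitude and rational $\mu$ it applies to the eigenvalues $\lambda_0^\pm$ of \cite{HW}. It also applies to the Benjamin--Feir pair $\lambda_1^\pm$ whenever this pair is purely imaginary and nonzero. The resulting solutions are wave trains with a permanent, time-periodic modulation.

\item {\sc Large amplitude.} Analytic global bifurcation theory \cite[Chapter 9]{BT} continues a branch through folds and secondary bifurcation points, and our definition allows both. For weak gravity there are waves close to \eqref{crapper}, including overhanging ones \cite{AAW}. These facts indicate the scope of Theorem \ref{thm:main} and are not used in its proof.

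\item {\sc No spectral assumption.} The frequencies of a large wave are not known. The hypotheses of our center theorem, Theorem \ref{thm:full}, are nevertheless verified along the whole branch. No twist condition is needed.

\item {\sc Limitations.} The wave is arbitrary, but the oscillation around it is small. We do not decide what happens for the excluded values of $\kappa$, $\e$ and $r$, nor whether the solutions are stable. The proof requires $\kappa>0$.
\end{enumerate}

We close by crediting the ideas on which the proof builds. Center theorems with small divisors go back to Craig--Wayne \cite{CW}. The use of eigenvalue variation for truncated self-adjoint operators, together with off-diagonal decay of their inverses, comes from Bourgain \cite{Bo} and Berti--Bolle \cite{BB}. The conjugations in Section \ref{sec:dec} follow Taylor \cite{Ta} and \cite{AB,BM}, and almost invariant projections for systems with growing gaps appear in \cite{Ne}. Checking non-resonance by continuation to zero amplitude is familiar from KAM theory near finite-gap solutions of integrable equations \cite{Ku}.

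\section{The full center theorem for gravity--capillary waves}

\paragraph{The water-wave equations.}
The fluid lies below an embedded curve $z(t,s)=x+iy$ with $z(t,s+2\pi N)=z(t,s)+2\pi N$. The potential $\Phi$ is harmonic and periodic, and $\nabla\Phi\to0$ as $y\to-\infty$. Let $\psi$ be its trace, and set $G(z)\psi:=|z_s|\,\pa_n\Phi$. In a frame moving with speed $c$, the equations on the surface are
\begin{equation}\label{ww}
\Im(\bar z_sz_t)=G(z)\psi+cy_s,\qquad
\Phi_t-c\Phi_x+\tfrac12|\nabla\Phi|^2+gy-\kappa\frac{\Im(\bar z_sz_{ss})}{|z_s|^3}=b(t).
\end{equation}
The function $b(t)$ is arbitrary, since it can be absorbed in $\Phi$. The energy in this frame is
\[
\mathcal H=\int_0^{2\pi N}\Big(\tfrac12\psi\,G(z)\psi+\tfrac g2y^2x_s+\kappa|z_s|+c\,\psi y_s\Big)ds .
\]

\paragraph{Stokes waves.}
For $g=1$ and $1/\kappa\notin\{2,3,\dots\}$, there is an analytic family of small steady solutions \cite[Theorem 2.1]{HW}. They are graphs $y=\eta(x)$, with
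\begin{equation}\label{stokes}
\begin{gathered}
\eta=\e\cos x+\e^2\eta_2\cos2x+O(\e^3),\qquad\psi=\e\tc\sin x+\e^2\psi_2\sin2x+O(\e^3),\\
c=\tc+c_2\e^2+O(\e^3),\qquad\tc:=\sqrt{g+\kappa},\qquad c_2=\frac{2\kappa^2+g\kappa+8g^2}{16\,\tc\,(g-2\kappa)},
\end{gathered}
\end{equation}
where $\eta_2,\psi_2$ are constants. For $g=0$, $\kappa=1$ the same expansion follows from \eqref{crapper}, after a vertical translation.

\begin{definition}\label{def:branch}
A \emph{Stokes branch} is a family $(z_\e(s),\psi_\e(s),c_\e)$, $\e\in I$, of steady solutions of \eqref{ww}, real analytic in $(\e,s)$, such that:
\begin{itemize}
\item[(i)] $z_\e$ is embedded, $z_\e(s+2\pi)=z_\e(s)+2\pi$, $z_\e(-s)=-\overline{z_\e(s)}$, and $\psi_\e$ is odd and $2\pi$-periodic;
\item[(ii)] the parametrization is normalized so that $|z_\e'|=\rho_\e$ does not depend on $s$;
\item[(iii)] near $\e=0$ the waves are \eqref{stokes}, up to an analytic change of parameter and a vertical translation.
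\end{itemize}
\end{definition}

\paragraph{Canonical coordinates.}
Define $Z(s,a):=z_\e+iz_\e'\,n(s,a)$, where $n$ is the small solution of
\[
\rho_\e^2\Big(n-\tfrac12n^2\Im(z_\e''/z_\e')\Big)=a .
\]
Then $\Im(\bar Z_sZ_a)=1$. We write nearby surfaces as $z(s)=Z(s,a(s))$. We take $a$ of zero mean, which fixes the volume, and we consider $\psi$ modulo constants. In these variables \eqref{ww} reads $a_t=\nabla_\psi\mathcal H$, $\psi_t=-\nabla_a\mathcal H$, as for graphs \cite{Za}; see Appendix \ref{app:A}. Put
\begin{equation}\label{u}
\sm_\e:=\sqrt{\kappa/\rho_\e^3},\qquad a=\sm_\e^{-1/2}u_1,\qquad\psi=\psi_\e+\sm_\e^{1/2}u_2,\qquad\cK_\e(u):=\frac{\mathcal H-\mathcal H|_{u=0}}{\sm_\e}.
\end{equation}
On functions of zero mean the system becomes
\begin{equation}\label{ham}
u_t=\sm_\e J\nabla\cK_\e(u),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\nabla\cK_\e(0)=0 .
\end{equation}
The function $\cK_\e$ is invariant under the involution $\mathcal Su(s):=(u_1(-s),-u_2(-s))$.

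\paragraph{Linearization.}
We fix $N\geq1$ and an integer $m\ge12$. Fourier frequencies $k$ belong to $\frac1N\Z$, and $D=-i\pa_s$. The next lemma is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:structure}
Locally in $\e$, for $u$ in a neighborhood of $0$ in $H^m$, the following hold.
\begin{itemize}
\item[(a)] $\cK_\e(u)\in\R$ and $\nabla\cK_\e(u)\in L^2$ are analytic in $(\e,u)$.
\item[(b)] The Hessian of $\cK_\e$ is the restriction to functions of zero mean of
\begin{equation}\label{hess}
\cB_\e(u)=\begin{pmatrix}-\pa_s\,(\rho_\e/|z_s|)^3\,\pa_s+\cD_{11}&\cD_{12}\\\cD_{21}&G(z)\end{pmatrix}.
\end{equation}
Each $\cD_{ij}$ is a finite sum of operators $f$, $f\pa_s$, $fG(z)\tilde f$, with coefficients $f,\tilde f\in C^1$ that are analytic in $(\e,u)$.
\item[(c)] $G(z)=|D|+R$, where $R:H^{-3}\to H^3$ is analytic in $(\e,u)$. If $u$ has only frequencies $|k|\le M$, with $M\geq1$, then $\|R\|_{H^{-p}\to H^p}\le C_pM^{2p+2}$ for every $p\geq0$.
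\item[(d)] These objects remain jointly analytic when a translation $s\mapsto s+\sigma$ of the reference wave is added as a parameter. They are covariant under simultaneous translation of the wave and of $u$.
\end{itemize}
At $u=0$ the coefficients are smooth and $R$ is smoothing, with analytic dependence on $\e$ in every norm.
\end{lemma}

Let $\cE$ be the space of pairs of zero mean with norm $\|u\|^2=\||D|u_1\|_{L^2}^2+\||D|^{1/2}u_2\|_{L^2}^2$. We identify quadratic forms on $\cE$ with operators on $\cE$. Then $\cB_\e(u)$ is bounded and analytic in $(\e,u)$. By Definition \ref{def:branch}(ii),
\begin{equation}\label{compact}
\cB_\e(0)=1+\cC_\e,
\end{equation}
where $\cC_\e$ gains half a derivative and is therefore compact. The form $(iJu,u)_{L^2}$ defines a compact, injective, self-adjoint operator $\cJ$.

The operator $\mathcal L_\e=\sm_\e J\cB_\e(0)$ has the eigenvalue $i\sm_\e\nu$, with eigenfunction $\bbf$, exactly when
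\begin{equation}\label{pencil}
(1+\cC_\e+\nu\cJ)\bbf=0 .
\end{equation}
From now on we call $\nu$ the eigenvalue. Thus real $\nu$ correspond to oscillations. The set of eigenvalues is invariant under $\nu\mapsto-\nu$ and $\nu\mapsto\bar\nu$, with multiplicities. In particular a simple real eigenvalue extends to a real analytic function $\nu(\e)$.

The following is our general result. It does not use Definition \ref{def:branch}(iii).

\begin{theorem}[Center theorem]\label{thm:full}
Let $\nu_0\ne0$ be a real eigenvalue at $\e_0\in I$. Assume that:
\begin{itemize}
\item[\rm(H1)] $\cB_{\e_0}(0)$ is injective on real functions with $\mathcal Su=u$;
\item[\rm(H2)] $\nu_0$ is algebraically simple, and $j\nu_0$ is not an eigenvalue for any integer $j\ge2$;
\item[\rm(H3)] $\nu'(\e_0)\ne0$.
\end{itemize}
Then there are a compact interval $I_0$ with $\e_0$ in its interior, constants $r_0,C>0$, and a Borel set $\mathcal G\subset I_0\times(0,r_0)$ satisfying
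\[
|\{\e\in I_0:(\e,r)\notin\mathcal G\}|\le2r^5\qquad\text{for all }r\in(0,r_0),
\]
with the following property. For $(\e,r)\in\mathcal G$, system \eqref{ham} has a solution $u(t)=rv(\omega_rt)$, where $v(\theta,s)$ is smooth and $2\pi$-periodic in $\theta$, and
\[
\sup_\theta\|v(\theta)-\Re(e^{i\theta}\bbf_\e)\|_{H^m}\le Cr,\qquad|\omega_r-\sm_\e\nu(\e)|\le Cr^2 .
\]
Here $\bbf_\e$ is an eigenfunction for $\nu(\e)$, normalized as in Section \ref{sec:gal}.
\end{theorem}

\paragraph{Ideas and scheme of proof.}
The high frequencies of the wave behave like $\sm_\e|k|^{3/2}$, and so depend on the wave, to leading order, only through the length of its surface. Condition (H3) says that the chosen frequency does not follow the same law. In Section \ref{sec:cont} we continue each eigenvalue back to $\e=0$, where (H1)--(H3) can be checked.

Periodic orbits of given energy are critical points of a functional, so the linearized problem is self-adjoint. In Section \ref{sec:gal} we truncate it to $|k|\le K$. By \eqref{compact} and (H3), its small eigenvalues all move in the same direction as $\e$ varies. For most $\e$, the inverse is therefore bounded by a fixed power of $K$.

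In Section \ref{sec:dec} we show that this inverse essentially does not transfer low frequencies to high ones. The tool is a frequency cutoff that commutes with the linearized flow to all orders. Its construction is local in time and involves no small divisors. An iteration with rapidly growing truncations then converges, without tame estimates or a reducibility scheme.

\section{Continuation of the Eigenvalues along the Branch}\label{sec:cont}

\begin{lemma}\label{lem:large}
For each compact interval $I'\subset I$ there are constants $\nu_*,C$ such that, for $\e\in I'$, every eigenvalue with $|\nu|\ge\nu_*$ is real. Along an analytic branch of such eigenvalues, $|\nu'|\le C|\nu|$.
\end{lemma}
\begin{proof}
Let $\bbf$ solve \eqref{pencil} with $\|\bbf\|=1$. Then $\|\cJ\bbf\|\le C/|\nu|$. Since $\cC_\e$ is compact and $\cJ$ is injective, we have $\|\cC_\e\bbf\|\le\frac14\|\bbf\|+C'\|\cJ\bbf\|$, uniformly on $I'$. Hence $\|\cC_\e\bbf\|\le\frac12$ for large $|\nu|$, and
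\[
-\nu\langle\cJ\bbf,\bbf\rangle=1+\langle\cC_\e\bbf,\bbf\rangle\ge\tfrac12 .
\]
So $\nu$ is real. Differentiating \eqref{pencil} and pairing with $\bbf$ gives $\nu'\langle\cJ\bbf,\bbf\rangle=-\langle\cC_\e'\bbf,\bbf\rangle$, which proves the bound.
\end{proof}

The operators $J\cB_\e(0)$ form an analytic family with compact resolvent. By \cite[VII-\S1.3]{Ka}, near each point of $I$ the eigenvalues in a bounded set are the branches of finitely many convergent Puiseux series.

By Lemma \ref{lem:large} and Gronwall's inequality, a branch cannot escape to infinity on a compact interval. Consequently \emph{every analytic germ of eigenvalues continues along every compact subinterval of $I$}, if we bypass finitely many points by small upper half-circles. The continuation is an eigenvalue. It has limits at the bypassed points, and its multiplicity is constant outside a finite set. Analytic identities between germs are preserved.

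We need the following information at $\e=0$. It is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:small}
\begin{itemize}
\item[(i)] Let $g=1$ and let $\kappa$ be transcendental. Every nonzero eigenvalue at $\e=0$ satisfies {\rm(H2)}, and its continuation $\nu(\e)$ is not constant.
\item[(ii)] Let $g=0$, $\kappa=1$, $N=1$. The same holds for the eigenvalues $k+k^{3/2}$, for all but finitely many non-square integers $k>0$.
\item[(iii)] In both cases, for small $\e\ne0$, {\rm(H1)} holds and the only eigenvalue near $0$ is $0$ itself.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:generic}
In both cases of Lemma \ref{lem:small} there is a countable subset of $I$ outside which {\rm(H1)} holds and infinitely many real eigenvalues satisfy {\rm(H2)} and {\rm(H3)}. In case {\rm(i)}, every nonzero real eigenvalue satisfies them.
\end{lemma}
\begin{proof}
By \eqref{compact}, Lemma \ref{lem:small}(iii) and the analytic Fredholm theorem, (H1) fails only on a discrete set.

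Outside a countable set of $\e$, each eigenvalue lies on an analytic branch of constant multiplicity. Countably many branches, each defined on an interval, suffice. Consider case (i), and let $\nu(\e)\not\equiv0$ be one of them. Continue it to $\e=0$. By Lemma \ref{lem:small}(iii), its limit there is nonzero.

Suppose the branch were multiple, or constant, or that $j\nu(\e)$ were another branch for some $j\geq2$. The same would hold for its continuation, contradicting Lemma \ref{lem:small}(i). Thus $\nu$ is simple. Moreover $\nu'$, and the difference between $j\nu$ and any other branch, are analytic functions that do not vanish identically. We discard their zeros, of which there are countably many. In case (ii), the same argument applies to the continuations of the eigenvalues listed there.

Finally, by Lemma \ref{lem:large}, a branch with $|\nu(0)|$ large enough satisfies $|\nu(\e)|\ge e^{-C|\e|}|\nu(0)|\ge\nu_*$ on $I'$, and is real there. This gives infinitely many real eigenvalues.
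\end{proof}

\section{Galerkin Representation and Variation of the Eigenvalues}\label{sec:gal}

From now on we assume (H1)--(H3).

\paragraph{The functional equation.}
Since $\nu=\nu(\e)$ is simple, $\langle\cJ\bbf_\e,\bbf_\e\rangle\ne0$; otherwise \eqref{pencil} would have a generalized eigenvector. Simplicity also lets us choose $\bbf_\e$ analytic in $\e$, with $\mathcal S\bar\bbf_\e=\bbf_\e$. Put $\be:=\Re(e^{i\theta}\bbf_\e)$, and denote averages in $\theta$ by $[\,\cdot\,]$. We normalize $\bbf_\e$ so that
\[
E:=\tfrac12\big[\langle\cB_\e(0)\be,\be\rangle\big]=\pm\tfrac12 .
\]
We work with real functions $v(\theta,s)$ of zero mean in $s$ that are \emph{reversible}, meaning $v(-\theta)=\mathcal Sv(\theta)$.

Let $\cK^r(v):=r^{-2}\cK_\e(rv)$, which is analytic also at $r=0$. For $U=(v,\tau)$ with $\tau\in\R$, set
\begin{equation}\label{F}
F(U):=\Big(J\pa_\theta v+\tau\nabla\cK^r(v),\ [\cK^r(v)]-E\Big).
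\end{equation}
A zero of $F$ gives the solution $u=rv(\omega_rt)$ of \eqref{ham}, with $\omega_r=\sm_\e/\tau$. At $r=0$, the point $U_*(\e):=(\be,1/\nu(\e))$ is a zero.

Let $\bH$ be the product of $\R$ and the reversible part of $L^2_\theta(\cE)$. The derivative of $F$ is the symmetric form on $\bH$
\[
DF(U)=\mathbb J+\bB(U),\qquad\mathbb J=\begin{pmatrix}J\pa_\theta&0\\0&0\end{pmatrix},\qquad\bB(U)=\begin{pmatrix}\tau\cB_\e(rv)&\nabla\cK^r(v)\\\nabla\cK^r(v)^*&0\end{pmatrix}.
\]
Let $\Pi_K$ be the projection on the frequencies $0<|k|\le K$. It acts as the identity on the scalar component.

For an integer $q\geq0$ and a given $K$, we use the norms
\[
|U|_q:=\sup_\theta\Big\|\Big(1+\frac{|D|}{\sqrt K}\Big)^qv\Big\|_{H^m}+|\tau| ,
\]
and the norms $|\cdot|_q^*$ defined in the same way with $L^2$ in place of $H^m$. For $q=0$ they do not depend on $K$.

By Lemma \ref{lem:structure}(d), the $s$-derivatives of $\nabla\cK^r(v)$ can be computed by the chain rule, as derivatives in the translation parameter. So $\pa_s^j\nabla\cK^r(v)$ is a sum of bounded multilinear expressions in $\pa_s^{j_1}v,\dots,\pa_s^{j_l}v$, with $j_1+\dots+j_l\le j$. Hence, for $|U|_0$ bounded and $r$ small:
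\begin{equation}\label{nonlin}
\begin{gathered}
U\mapsto F(U)-\mathbb JU\ \text{ and its first two derivatives are bounded from }|\cdot|_q\text{ to }|\cdot|_q^*\\
\text{on }|\cdot|_q\text{-bounded sets, by constants independent of }K.
\end{gathered}
\end{equation}
For $q=0$, all derivatives in $(\e,U)$ are bounded. The same chain rule gives
\begin{equation}\label{band}
\|\pa_s^j\nabla\cK^r(v)\|_{L^2}\le C_jM^j\qquad\text{if }v=\Pi_Mv .
\end{equation}

\begin{lemma}[Approximate solutions]\label{lem:app}
The operator $\bL_*:=DF(U_*)$ at $(\e,r)=(\e_0,0)$ is injective. For every $p$ there are an interval $I_0$ around $\e_0$ and functions $W_1,\dots,W_p$, smooth in $(\e,\theta,s)$, such that
\[
U^{\rm app}:=U_*+\sum_{i=1}^pr^iW_i\qquad\text{satisfies}\qquad|F(U^{\rm app})|_0^*\le Cr^{p+1}.
\]
The scalar component of $W_1$ vanishes.
\end{lemma}
\begin{proof}
On the harmonic $e^{ij\theta}$, the operator $J\pa_\theta+\nu^{-1}\cB_\e(0)$ equals $\nu^{-1}(1+\cC_\e+j\nu\cJ)$. It is Fredholm of index zero. At $\e_0$, in the reversible class, it is invertible for $j=0$ by (H1) and for $|j|\ge2$ by (H2).

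For $|j|=1$ its kernel is $\R\be$. Let $(h,\hat\tau)\in\ker\bL_*$. Pairing the first equation with $\be$ gives $E\hat\tau=0$. So $h\in\R\be$, and the second equation gives $h=0$. Thus $\bL_*$ is injective, and it is invertible on trigonometric polynomials in $\theta$ of any fixed degree. For degree at most $p+1$, invertibility persists for $\e$ near $\e_0$. The inverse preserves smoothness in $s$, because $\cC_\e$ and $\cJ$ gain derivatives.

Now expand $F$ in powers of $r$. The equation for $W_i$ has this operator on the left. Its right-hand side is a smooth trigonometric polynomial of degree at most $i+1$, determined by the previous terms. For $i=1$ it contains only the harmonics $0,\pm2$ and has zero scalar component. This gives the last assertion.
\end{proof}

\begin{lemma}[Variation of the eigenvalues]\label{lem:var}
There is $\gamma_0>0$ such that, after shrinking $I_0$, the following holds for any fixed $C_0$ and all small $r$. Let $K\ge1/r$, let $I'\subset I_0$ be an interval, and let $U(\e)$ be a smooth family on $I'$ with
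\begin{equation}\label{close}
|U-U_*|_0+|\pa_\e(U-U_*)|_0\le C_0r .
\end{equation}
Then the eigenvalues of $\bL_K(\e):=\Pi_KDF(U(\e))\Pi_K$ on $\Pi_K\bH$ are Lipschitz in $\e$, with a uniform constant. Moreover, for $0<\gamma\le\gamma_0/4$,
\[
\big|\{\e\in I':\operatorname{dist}(0,\operatorname{spec}\bL_K(\e))\le\gamma\}\big|\le CK^{5/2}\gamma .
\]
\end{lemma}
\begin{proof}
Put $\beta:=(1/\nu)'(\e_0)$, which is nonzero by (H3). By \eqref{compact}, the derivative of $\bB(U_*(\e))$ at $(\e_0,r=0)$ equals $\beta+\mathbb T$. Here $\mathbb T$ is the sum of a finite-rank operator and a compact operator on $\cE$ acting pointwise in $\theta$.

We claim that there are $\gamma_0$ and $K_*$ such that
\begin{equation}\label{claim}
K\ge K_*,\quad h=\Pi_Kh,\quad\|h\|=1,\quad\|\Pi_K\bL_*h\|\le\gamma_0\qquad\Longrightarrow\qquad\|\mathbb Th\|\le|\beta|/4 .
\end{equation}
Otherwise there are unit vectors $h_i$ with $K_i\to\infty$, $\Pi_{K_i}\bL_*h_i\to0$ and $\|\mathbb Th_i\|>|\beta|/4$. Every weak limit lies in $\ker\bL_*$, so $h_i\rightharpoonup0$. Since $\mathbb Jh_i$ is bounded, each Fourier coefficient of $h_i$ in $s$ is bounded in $H^1_\theta$. It therefore tends to $0$ strongly in $L^2_\theta$. A compact operator on $\cE$ is a norm limit of its restrictions to finitely many Fourier modes. Hence $\mathbb Th_i\to0$, a contradiction.

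On $\Pi_K\bH$ the operator $\mathbb J$ has compact resolvent. Its eigenvalues are $\pm j|k|^{-3/2}$, with $j\in\Z$, together with one additional zero. Both $\bB$ and its total derivative $\bB'$ in $\e$ are uniformly bounded. So the eigenvalues of $\bL_K$, listed in increasing order, are uniformly Lipschitz and stay within a bounded distance of those of $\mathbb J$. At most $CK^{5/2}$ of them can enter $[-\gamma_0,\gamma_0]$.

If $I_0$ and $r$ are small, then by \eqref{close} the operators $\bB$ and $\bB'$ are within $\gamma_0/2$ and $|\beta|/4$, respectively, of their values at $(\e_0,0)$. For almost every $\e$, an eigenvalue $e(\e)$ satisfies $e'=\langle\bB'h,h\rangle$ for some unit eigenvector $h$. If $|e|\le\gamma_0/2$, then \eqref{claim} applies to $h$, and so $|e'-\beta|\le|\beta|/2$. Thus each eigenvalue can cross $[-\gamma,\gamma]$ only once, and does so with speed at least $|\beta|/2$. Summing over the eigenvalues proves the estimate.
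\end{proof}

\section{Frequency-Decoupling}\label{sec:dec}

Let $U=(v,\tau)$ be an exact solution of the truncated problem,
\begin{equation}\label{galerkin}
v=\Pi_Mv,\qquad\Pi_MF(U)=0,\qquad|U-U_*|_0\le C_0r .
\end{equation}
Let $L(\theta):=\tau J\cB_\e(rv(\theta))$, given by \eqref{hess} and acting on all periodic functions, including constants. Let $Q$ be a large parameter. In this section constants are independent of $M,Q,\e,r$ and $U$.

A family of operators $T(\theta)$ is called \emph{negligible} if its Fourier matrix satisfies
\begin{equation}\label{negl}
|T_{kk'}|\le C_p(Q+|k|+|k'|)^{-p}\qquad\text{for all }p .
\end{equation}

\begin{lemma}[Almost invariant cutoff]\label{lem:cutoff}
There is $\chi_0$, depending only on $m$, with the following property. For $Q\ge M^{\chi_0}$ there is a smooth $2\pi$-periodic family $X(\theta)$, with entries bounded by a fixed power of $Q$, such that:
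\begin{itemize}
\item[(i)] $\pa_\theta X-[L,X]$ is negligible;
\item[(ii)] the entries of $X-1$ with $\min(|k|,|k'|)\le Q/4$ satisfy \eqref{negl};
\item[(iii)] the entries of $X$ with $\max(|k|,|k'|)\ge8Q$ satisfy \eqref{negl}.
\end{itemize}
\end{lemma}

The proof occupies the next two subsections.

\subsection{First Step: Passage to Arclength}

The function $v$ solves the ordinary differential equation $\pa_\theta v=\tau J\Pi_M\nabla\cK^r(v)$. On $H^m$, every derivative of its vector field is $O(M^m)$. Hence $\|\pa_\theta^i\pa_s^jv\|_{H^m}\le C_iM^{mi+j}$. By Lemma \ref{lem:structure}(b),(d) and the chain rule, each coefficient $f$ in \eqref{hess} satisfies
\[
|\pa_\theta^i\pa_s^jf|\le C_{ij}M^{m(i+j)} .
\]

Let $\ell(\theta)$ be the mean of $|z_s|$. Define a diffeomorphism and its composition operator by
\[
y=\phi(\theta,s):=s+\pa_s^{-1}\big(|z_s|/\ell-1\big),\qquad\mathcal Ph:=h\circ\phi .
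\]
In this section $y$ denotes this new variable. For small $r$ we have $\frac34\le\phi_s\le\frac43$. Derivatives of order $n$ of $\phi$, of its inverse, and of the coefficients written in the variables $(\theta,y)$, are $O(M^{C_1n})$, where $C_1$ depends only on $m$. We set $\delta:=1/8$ and choose $\chi_0$ so that $M^{C_1+2}\le Q^\delta$.

Call an operator \emph{low} if, with $C$ independent of $p$,
\begin{equation}\label{low}
|T_{kk'}|\le C_pQ^C\Big(1+\frac{|k|+|k'|}{\sqrt Q}\Big)^{-p}\qquad\text{for all }p .
\end{equation}
By Lemma \ref{lem:structure}(c), $R$ is low.

The entries of $\mathcal P$ are oscillatory integrals with phase $k'\phi(s)-ks$. Unless $\frac12\le k/k'\le2$, the derivative of this phase has size at least $c(|k|+|k'|)$. Integration by parts then gives \eqref{low} for these entries. The same is true for $\mathcal P^{-1}$ and for multiplication by the coefficients. Consequently, all these operators commute with the Hilbert transform $\mathfrak H=-i\operatorname{sgn}D$ up to low operators. Composition with them, or with $\pa_s$, preserves the classes of low and of negligible operators.

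Since $|D|=\mathfrak H\pa_s$, formula \eqref{hess} gives
\[
\mathcal P^{-1}(\pa_\theta-L)\mathcal P=\pa_\theta-\tilde L,\qquad\tilde L=\operatorname{Op}(\sa)+\text{(a low operator)},
\]
where
\begin{equation}\label{symbol}
\sa(\theta,y,\xi)=\tau\begin{pmatrix}0&\phi_s|\xi|\\-(\rho_\e/\ell)^3\phi_s^{-1}\xi^2&0\end{pmatrix}+\begin{pmatrix}\sa_{11}&0\\\sa_{21}&\sa_{22}\end{pmatrix}.
\end{equation}
On each half-line $\pm\xi>0$, the $\sa_{ij}$ are polynomials in $\xi$ of degree at most one. Derivatives of order $n$ of their coefficients are $O(Q^{\delta(n+1)})$. The first matrix has eigenvalues
\[
\pm i\,b(\theta)|\xi|^{3/2},\qquad b:=\tau(\rho_\e/\ell)^{3/2}.
\]
They do not depend on $y$, and $|b|$ is bounded above and below.

\subsection{Second Step: Construction of the Cutoff}

Let $S^\alpha$ be the class of periodic symbols on $\{Q/2\le|\xi|\le4Q\}$ satisfying
\[
|\pa_\theta^i\pa_y^j\pa_\xi^n\mathsf b|\le C_{ijn}Q^{\alpha+\delta(i+j)-n}.
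\]
We compute modulo $S^{-\infty}$, with the associative product
\[
\mathsf b\#\mathsf c=\sum_n\frac1{n!}\,\pa_\xi^n\mathsf b\,D_y^n\mathsf c .
\]
Each term is of order $1-\delta$ lower than the previous one. Asymptotic series are summed in the usual way, by keeping the $n$-th term only when $Q$ exceeds a suitable threshold. Commutators below refer to $\#$, with $[\pa_\theta,\mathsf b]=\pa_\theta\mathsf b$.

\emph{Diagonalization.} Conjugate \eqref{symbol} by the constant matrix $\operatorname{diag}(Q^{1/2},1)$. Its first term is then in $S^{3/2}$ and its second in $S^{1+\delta}$. The first term is diagonalized by a matrix that lies in $S^0$ together with its inverse. After conjugation by this matrix, $\pa_\theta-\sa$ becomes
\[
\pa_\theta-ib|\xi|^{3/2}\operatorname{diag}(1,-1)-\mathsf r,\qquad\mathsf r\in S^{1+\delta}.
\]

Suppose the off-diagonal part of $\mathsf r$ is in $S^\alpha$, with $\alpha\le1+\delta$. Dividing its entries by $\pm2ib|\xi|^{3/2}$ gives an off-diagonal symbol $\mathsf e\in S^{\alpha-3/2}$ whose matrix commutator with the leading term cancels it. Conjugation by $1+\mathsf e$ leaves an off-diagonal part in $S^{\alpha-1/2+\delta}$. Iterating, we obtain a diagonal system modulo $S^{-\infty}$.

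\emph{Removal of the dependence on $y$.} Each diagonal entry has the form
\[
\pa_\theta-\mathsf d-\mathsf r,\qquad\mathsf d=\pm ib|\xi|^{3/2}+\mathsf d_1(\theta,\xi),\qquad\mathsf d_1\in S^{1+\delta},\quad\mathsf r\in S^\alpha,
\]
initially with $\mathsf d_1=0$ and $\alpha=1+\delta$. Let $\langle\mathsf r\rangle$ be the mean of $\mathsf r$ in $y$, and solve
\[
\pa_\xi\big(\pm ib|\xi|^{3/2}\big)\,D_y\mathsf e=\mathsf r-\langle\mathsf r\rangle,\qquad\mathsf e\in S^{\alpha-1/2}.
\]
These symbols are scalar, so $\operatorname{ad}_{\mathsf e}=[\mathsf e,\cdot\,]$ lowers the order by at least $\frac12-2\delta=\frac14$. Hence $\exp(\operatorname{ad}_{\mathsf e})$ is a well-defined automorphism, which preserves each $S^{\alpha'}$. Moreover
\[
[\mathsf e,\mathsf d]+\mathsf r-\langle\mathsf r\rangle\in S^{\alpha-1/4},\qquad[\mathsf e,\mathsf r]\in S^{\alpha-1/4},\qquad\pa_\theta\mathsf e\in S^{\alpha-1/4}.
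\]
The automorphism therefore sends $\pa_\theta-\mathsf d-\mathsf r$ to $\pa_\theta-(\mathsf d+\langle\mathsf r\rangle)$, modulo $S^{\alpha-1/4}$. We iterate. The orders of the generators tend to $-\infty$, so the composition converges. It transforms the entry into $\pa_\theta-\mathsf d_\infty(\theta,\xi)$.

\emph{The cutoff.} Let $\zeta$ be smooth, with $\zeta(\xi)=1$ for $|\xi|\le1$ and $\zeta(\xi)=0$ for $|\xi|\ge2$. The symbol $\zeta(\xi/Q)$ commutes with $\pa_\theta-\mathsf d_\infty$. Undoing all the transformations, we obtain a matrix symbol $\mathsf x\in S^{1/2}$ such that
\begin{equation}\label{formal}
\pa_\theta\mathsf x=\sa\#\mathsf x-\mathsf x\#\sa\pmod{S^{-\infty}}.
\end{equation}
All the operations are local in $\xi$ and fix the identity. So $\mathsf x=1$ for $|\xi|\le Q$ and $\mathsf x=0$ for $|\xi|\ge2Q$, and we extend $\mathsf x$ by these values. Put $\tilde X:=\operatorname{Op}(\mathsf x)$. Its entries with $|k-k'|\ge Q/8$ satisfy \eqref{negl}.

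If $T$ is low, then $T(\tilde X-1)$ and $(\tilde X-1)T$ are negligible, and so is $[T,\tilde X]$. Next consider the column $k'$ of $\pa_\theta\tilde X-[\operatorname{Op}(\sa),\tilde X]$. Up to a negligible error, $\operatorname{Op}(\sa)$ moves the frequency $k'$ by at most $\max(Q,|k'|)/8$. If $|k'|\le3Q/4$ or $|k'|\ge3Q$, it thus stays in a region where $\mathsf x$ is constant, and the column is negligible. For the remaining $k'$, Taylor's formula in $\xi$ shows that composition of the operators is given by $\#$ to all orders, and \eqref{formal} applies.

Thus $\pa_\theta\tilde X-[\tilde L,\tilde X]$ is negligible, and $X:=\mathcal P\tilde X\mathcal P^{-1}$ satisfies (i). Properties (ii) and (iii) hold because $\mathcal P^{\pm1}$ change frequencies by at most a factor $2$, up to low operators. This proves Lemma \ref{lem:cutoff}. \qed

\subsection{Iteration and Proof of the Main Results}

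Fix an integer $\chi\ge\max(2\chi_0,10)$, and put $d:=m+13$.

\begin{lemma}\label{lem:inverse}
Let $U$ satisfy $|U-U_*|_0\le C_0r$, and assume that $\bL_K=\Pi_KDF(U)\Pi_K$ has an inverse of norm at most $K^9$ on $\Pi_K\bH$. Then
\begin{equation}\label{inv}
|\bL_K^{-1}\mathbf g|_q\le C_qK^{d-2}|\mathbf g|_q^*
\end{equation}
holds for $q=0$. If in addition $U$ satisfies \eqref{galerkin} and $K=M^\chi$, then it holds for every $q$.
\end{lemma}
\begin{proof}
Let $(h,\hat\tau)=\bL_K^{-1}\mathbf g$, where $\mathbf g=(f,f_0)$. The equation bounds $\pa_\theta h$ in $L^2_\theta(H^m)$ by $CK^{m+10}|\mathbf g|_0^*$, and $h$ obeys the same bound. Sobolev's inequality in $\theta$ gives the case $q=0$.

Now let $\sqrt K\le Q\le K/8$, so that $Q\ge M^{\chi_0}$. Suppose $|\mathbf g|_0^*\le1$ and $f$ has only frequencies $|k|\le Q/4$. We claim that the part of $h$ with $|k|>8Q$ is $O(K^{-\infty})$.

Put $\mathbf b:=\nabla\cK^r(v)$. Then
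\[
(\pa_\theta-L)h=-J(f-\hat\tau\mathbf b)+f_1,
\]
where $f_1$ is polynomially bounded in $K$ and has only the frequencies $k=0$ and $|k|>K$. By \eqref{band}, the part of $\mathbf b$ with $|k|>Q/4$ is $O(K^{-\infty})$. We apply $X$ and use Lemma \ref{lem:cutoff}. Up to errors $O(K^{-\infty})$:
\begin{itemize}
\item $X$ commutes with $\pa_\theta-L$;
\item $X$ fixes $Jf$, $J\mathbf b$ and the zero mode of $f_1$, and annihilates the rest of $f_1$;
\item $\Pi_KXh=Xh$, and $Xh$ and $h$ have the same scalar product with $\mathbf b$.
\end{itemize}
Let $h_1$ be the real reversible part of $\Pi_KXh$. Taking this part commutes with $\bL_K$, so
\[
\bL_K(h_1,\hat\tau)=\mathbf g+O(K^{-\infty}).
\]
By the case $q=0$, we get $h-h_1=O(K^{-\infty})$. Lemma \ref{lem:cutoff}(iii) now proves the claim.

A general $\mathbf g$ is the sum of its scalar component and $O(K)$ pieces with frequencies $\pm k'$. For each piece take $Q=\max(4|k'|,\sqrt K)$, with $k'=0$ for the scalar component. On $|k|\le8Q$, the weight $(1+|k|/\sqrt K)^q$ is at most $C_q$ times its value at $k'$. The output with $|k|>8Q$ is either absent or $O(K^{-\infty})$. Summing over the pieces proves \eqref{inv}.
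\end{proof}

The point of \eqref{inv} is that the power of $K$ does not depend on $q$.

\begin{proof}[Proof of Theorem \ref{thm:full}]
Set $p:=6d\chi$ and $q:=10d\chi+2$. Choose $I_0$, of length at most $1$, as in Lemmas \ref{lem:app} and \ref{lem:var}. The constant $r_0$ is chosen last. For $r<r_0$ put
\[
K_0:=\lceil1/r\rceil,\qquad K_{n+1}:=K_n^\chi,\qquad U_{-1}:=\Pi_{K_0}U^{\rm app}.
\]
Then $|F(U_{-1})|_0^*\le K_0^{-p}$.

At stage $n\ge0$ we divide $I_0$ into $K_n^{10}$ equal closed intervals. We retain some of those that lie in intervals retained at stage $n-1$; at stage $-1$ we retain $I_0$. On each retained interval we construct a smooth family $U_n(\e)=\Pi_{K_n}U_n(\e)$ such that $\Pi_{K_n}F(U_n)=0$ and
\begin{equation}\label{ind}
\begin{gathered}
|U_n-U_{n-1}|_0+|\pa_\e(U_n-U_{n-1})|_0\le K_n^{-10},\\
|\pa_\e^2U_n|_0\le CK_n^{3d},\qquad|F(U_n)|_0^*\le K_{n+1}^{-5d}.
\end{gathered}
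\end{equation}
The first bound implies \eqref{close} at every stage, with a fixed $C_0$. Assume the previous stages are complete, and write $K=K_n$ and $\bL_K=\Pi_KDF(U_{n-1})\Pi_K$.

\emph{Exclusion of parameters.} Discard an interval of stage $n$ if, at one of its points, the spectrum of $\bL_K$ meets $[-K^{-9},K^{-9}]$. By the Lipschitz bound, the spectrum then meets $[-2K^{-9},2K^{-9}]$ at all of its points. At most $K$ intervals were retained at stage $n-1$, because $\chi\ge10$. By Lemma \ref{lem:var}, the discarded measure is at most
\[
CK\cdot K^{5/2}\cdot K^{-9}\le K^{-5}.
\]
On the retained intervals Lemma \ref{lem:inverse} applies.

\emph{The new solution.} Let $n\ge1$. The residual $F(U_{n-1})$ consists of the frequencies $|k|>K_{n-1}$ of $\tau_{n-1}\nabla\cK^r(v_{n-1})$. By \eqref{band}, its part with $|k|>\sqrt K$ is $O(K^{-\infty})$, also in the weighted norm. On its other part the weight is at most $2^q$. Hence $|F(U_{n-1})|_q^*\le C_qK^{-5d}$. Also $|U_{n-1}|_q\le2|U_{n-1}|_0$, since $K_{n-1}\le K^{1/10}$.

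For $h=\Pi_Kh$, the equation $\Pi_KF(U_{n-1}+h)=0$ reads
\[
h=-\bL_K^{-1}\Pi_K\big(F(U_{n-1})+\mathcal Q(h)\big),
\]
where $\mathcal Q$ is the quadratic Taylor remainder. By \eqref{nonlin} and \eqref{inv}, the right-hand side is a contraction of the ball $|h|_q\le K^{1-4d}$. It is also a contraction of the ball $|h|_0\le K^{1-4d}$. Let $U_n:=U_{n-1}+h$, where $h$ is the fixed point. Since $|U_n|_q$ is bounded, \eqref{nonlin} gives
\begin{equation}\label{res}
|F(U_n)|_0^*=\sup_\theta\|(1-\Pi_K)\tau_n\nabla\cK^r(v_n)\|_{L^2}\le C_qK^{-q/2}\le K_{n+1}^{-5d}.
\end{equation}

For $n=0$ we use the same contraction with weight exponent $0$. It gives $|h|_0\le K_0^{d-p}$, and hence $|F(U_0)|_0^*\le CK_0^{d-p}\le K_1^{-5d}$.

\emph{Dependence on $\e$.} By a Neumann series, the inverse of $\Pi_KDF(U_n)\Pi_K$ is bounded by $K^d$ from $|\cdot|_0^*$ to $|\cdot|_0$. So $U_n$ is smooth in $\e$. Differentiating its equation twice gives $|\pa_\e U_n|_0\le CK^d$ and $|\pa_\e^2U_n|_0\le CK^{3d}$.

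Apply Taylor's formula to $h$ with step $K^{-7d/2}$, which is much shorter than the interval. We obtain
\[
|\pa_\e h|_0\le2K^{1-d/2}+CK^{-d/2}.
\]
Since $d\ge25$, this completes the proof of \eqref{ind}.

\emph{Conclusion.} Let $\mathcal G$ be the set of $(\e,r)$ retained at every stage. For fixed $r$, its complement has measure at most $\sum_nK_n^{-5}\le2r^5$. For fixed $K_0$, the $U_n$ are continuous in $(\e,r)$ where they are defined, and retaining a given interval is an open condition on $r$. So $\mathcal G$ is a Borel set.

On $\mathcal G$, the $U_n$ converge to a zero $U$ of $F$, with $|U-U_{-1}|_0\le2r^{10}$. Together with Lemma \ref{lem:app}, this gives the estimates in the theorem.

It remains to prove smoothness. For any larger $q$, the contraction argument applies to all sufficiently large $n$, and by uniqueness it produces the same $U_n$. So \eqref{res} gives $|F(U_n)|_0^*=O(K_n^{-\infty})$, and then $|U_{n+1}-U_n|_0=O(K_{n+1}^{-\infty})$. Since $U_{n+1}-U_n$ has only frequencies $|k|\le K_{n+1}$, the convergence holds in every Sobolev norm in $s$. Smoothness in $\theta$ follows from the equation.
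\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:crapper}]
Fix $N$ and $m$. The pairs $(\e,\nu)$ satisfying (H1)--(H3) are covered by countably many of the graphs $\{(\e,\nu(\e)):\e\in I_0\}$ given by Theorem \ref{thm:full}. For each of them,
\[
\int_{I_0}\int_0^{r_0}r^{-5}\,\mathbf 1_{\{(\e,r)\notin\mathcal G\}}\,dr\,d\e\le2r_0 .
\]
The inner integral is therefore finite for almost every $\e$. For such $\e$, the excluded $r$ in $(0,r_1)$ have measure $o(r_1^5)$. We remove the union of these countably many null sets, over all $N$ and $m$, and apply Lemma \ref{lem:generic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The admissible $\e$ for which the wave is not flat are dense, and $r$ can be arbitrarily small. This gives the approximation. Overhanging is an open condition in $C^1$.

Suppose one of these solutions had a surface of permanent form. The surface stays for all time within $O(r)$ of a fixed non-flat curve, so for small $r$ its speed in the moving frame must vanish. Then $u_1$ is independent of time, which forces the first component of $\bbf$ to vanish. The first equation of the eigenvalue problem then gives $G(z_\e)\bbf_2=0$. So $\bbf=0$, a contradiction.
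\end{proof}

\appendix
\section{Structure of the Hamiltonian}\label{app:A}

In this appendix we prove \eqref{ham} and Lemma \ref{lem:structure}.

\paragraph{The Dirichlet--Neumann operator.}
Let $\Psi$ be the harmonic conjugate of $\Phi$, and let $\psi^*$ be its trace, chosen with zero mean. Then $G(z)\psi=-\psi^*_s$. The map $w=e^{-iz/N}$ sends the fluid to the interior of a Jordan curve $w(s)$, traversed clockwise. Put $w_0(s):=e^{-is/N}$ and
\[
Tf(s):=-\frac1{\pi i}\int_0^{2\pi N}\pa_{s'}\log\Big(\frac{w(s)-w(s')}{w_0(s)-w_0(s')}\Big)f(s')\,ds' .
\]
Write $T=T_1+iT_2$, where $T_1,T_2$ have real kernels. Let $\mathsf M$ denote the mean. Plemelj's formula for $f=\psi+i\psi^*$ reads $f=(\mathsf M-i\mathfrak H+T)f$. Its imaginary part is
\[
(1-T_1)\psi^*=(T_2-\mathfrak H)\psi .
\]
The operator $\mathsf M+T_1$ is the double-layer operator of the Jordan curve. It has $1$ as an algebraically simple eigenvalue, with the constants as eigenfunctions \cite[Chapter 6]{Kr}. Hence $1-T_1$ is invertible, and
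\[
G(z)=|D|+R,\qquad R=\pa_s\big(1+T_1(1-T_1)^{-1}\big)(T_1\mathfrak H-T_2).
\]

Since the curve is embedded, the quotient inside the logarithm stays away from zero. For $u\in H^m$ with $m\ge12$, the kernel of $T$ is of class $C^8$ and depends analytically on $(\e,u)$. If $u$ has only frequencies $|k|\le M$, the $C^n$ norm of the kernel is at most $C_nM^n$. This proves (c).

\paragraph{First and second variations.}
Under a variation $(\hat a,\hat\psi)$, the surface moves by $Z_a\hat a$. The variation of $\Phi$ has trace $\hat\psi-B\hat a$, where $B:=\nabla\Phi\cdot Z_a$. Using $\Im(\bar z_sZ_a)=1$, we find
\[
\nabla_\psi\mathcal H=G\psi+cy_s,\qquad
\nabla_a\mathcal H=\tfrac12|\nabla\Phi|^2-B\,G\psi-c\,\psi_s\Im Z_a+gy-\kappa\frac{\Im(\bar z_sz_{ss})}{|z_s|^3}.
\]
We also have
\[
\Im(\bar z_sz_t)=a_t,\qquad\Phi_t=\psi_t-Ba_t,\qquad\psi_s\Im Z_a=By_s+\Phi_x .
\]
Therefore \eqref{ww} is equivalent to $a_t=\nabla_\psi\mathcal H$ and $\psi_t=-\nabla_a\mathcal H$, the latter modulo functions of time. This is \eqref{ham}.

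On the surface, $\nabla\Phi$ is a pointwise analytic function of $(s,a,a_s,\psi_s,G\psi)$. The curvature equals $a_{ss}/|z_s|^3$ plus a pointwise analytic function of $(s,a,a_s)$. Together with (c), this proves (a).

Differentiating $G\psi=-\pa_s(\Psi\circ z)$ shows that the variation of $G\psi$ is
\[
G(\hat\psi-B\hat a)-\pa_s(V\hat a),\qquad V:=\nabla\Psi\cdot Z_a .
\]
The chain rule and the scaling \eqref{u} now give (b). All these formulas commute with translations in $s$, and the reference wave is analytic in $(\e,s)$. This proves (d) and the last assertion of the lemma. \qed

\section{Expansion of the Eigenvalues at Small Amplitude}\label{app:B}

Here we prove Lemma \ref{lem:small}. Eigenvalues do not depend on the choice of coordinates, so we use the graph variables $(\eta,\psi)$ and the parameter $\e$ of \eqref{stokes}. Put $\Omega(k):=\sqrt{|k|(g+\kappa k^2)}$. At $\e=0$, the equation for the eigenvalue $i\omega$ at frequency $k$ has the matrix
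\[
\mathsf M_k(\omega)=\begin{pmatrix}g+\kappa k^2&i(\omega-\tc k)\\-i(\omega-\tc k)&|k|\end{pmatrix}.
\]
The eigenvalues and eigenvectors are
\[
\omega_0=\tc k+\varsigma,\qquad\varsigma=\pm\Omega(k),\qquad\bbf=(1,\,i\varsigma/|k|)\,e^{ikx},\qquad k\in\tfrac1N\Z\setminus\{0\}.
\]

\paragraph{The eigenvalue zero.}
In both cases $\omega_0=0$ occurs only for $k=\pm1$, with total multiplicity two. For small $\e\neq0$, zero is still an eigenvalue, by translation invariance. Since the spectrum is symmetric under $\nu\mapsto-\nu$, both eigenvalues remain at zero.

In the symmetric class the kernel at $\e=0$ is one-dimensional, and $c_2\ne0$. Thus $dc/d\e\ne0$ for small $\e\ne0$. By the exchange-of-stability theorem \cite{CR}, the linearization in that class is invertible there. This proves (iii).

\paragraph{Non-resonance.}
Suppose that, for some integer $j\geq1$,
\begin{equation}\label{reson}
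j(\tc k+\varsigma)=\tc k'+\varsigma'\ne0 .
\end{equation}
We show that $j=1$ and $(k,\varsigma)=(k',\varsigma')$, which is (H2).

In case (i), $\kappa$ is transcendental and $k,k'$ are rational, so \eqref{reson} is an identity between algebraic functions of $\kappa$. The function $\Omega(k)$ has a branch point at $\kappa=-1/k^2$. If $|k|\ne1$, this forces $|k'|=|k|$ and $j\varsigma=\varsigma'$, and the conclusion follows. If $|k|=1$, it forces $|k'|=1$. The left side is then $\pm2j\tc$ and the right side is $\pm2\tc$, and we conclude again.

In case (ii), $k^{3/2}$ is irrational. Square roots of distinct square-free integers are linearly independent over $\mathbb Q$. So \eqref{reson} gives $k'=jk$ and $jk^{3/2}=(jk)^{3/2}$, and hence $j=1$.

\paragraph{The second-order coefficient.}
By complex conjugation we may assume $k>0$. Expand the Hessian at the wave \eqref{stokes} as $\mathsf B_0+\e\mathsf B_1+\e^2\mathsf B_2+\cdots$. The operator $\mathsf B_1$ shifts frequencies by $\pm1$. The operator $\mathsf B_2$ is the sum of three terms:
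\begin{itemize}
\item the term $-c_2J\pa_x$;
\item a term linear in $(\eta_2,\psi_2)$, which shifts frequencies by $\pm2$;
\item a term $\tilde{\mathsf B}_2$, quadratic in $(\cos x,\tc\sin x)$.
\end{itemize}
Let $\mathbf g_\pm$ be the component of $\mathsf B_1\bbf$ at frequency $k\pm1$; it is omitted if $k\pm1=0$. Perturbation theory for a simple eigenvalue gives $\omega=\omega_0+\e^2\omega_2+O(\e^3)$, where, with averaged scalar products,
\begin{equation}\label{omega2}
\omega_2=c_2k+\frac k{2\varsigma}\Big((\tilde{\mathsf B}_2\bbf,\bbf)-\sum_\pm\big(\mathsf M_{k\pm1}(\omega_0)^{-1}\mathbf g_\pm,\mathbf g_\pm\big)\Big).
\end{equation}
The determinants of the matrices inverted here are
\[
\Delta_\pm=\Omega(k\pm1)^2-(\varsigma\mp\tc)^2 .
\]
Since $\rho_\e=1+\e^2/4+O(\e^3)$ and $\nu=\omega\rho_\e^{3/2}/\sqrt\kappa$, it suffices to show that
\[
\Gamma:=\omega_2+\tfrac38\omega_0\ne0 .
\]

\emph{Case (i).} For fixed rational $k$, $\Gamma$ is a rational function with algebraic coefficients on the conic
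\[
\varsigma^2=k(1+\kappa k^2),\qquad\kappa=\tc^2-1 .
\]
The only denominators in the second term of \eqref{omega2} are $\varsigma$ and $\Delta_\pm$. Consider the real points with $\kappa>0$ and $\varsigma=+\Omega(k)$. Since $\Omega$ is increasing in $|k|$ and $\tc=\Omega(1)$, we have $\Delta_+>0$ and $\Delta_-<0$ there. On the other hand, $c_2$ has a pole at $\kappa=1/2$. Therefore $\Gamma$ has a pole at that point.

For $k\ne1$ the conic is irreducible. So $\Gamma$ has finitely many zeros on it, all with algebraic coordinates, and this covers both signs of $\varsigma$. For $k=1$ the only nonzero eigenvalue has $\varsigma=\tc$, and the same argument applies on that line. Hence $\Gamma\ne0$ for transcendental $\kappa$.

\emph{Case (ii).} Put $k=t^2$ and $\varsigma=t^3$. For $k>2$, the only absolute values that occur in \eqref{omega2} are those of positive frequencies, so $\Gamma$ is a rational function of $t$. The cubic part of the Hamiltonian is $\frac12\int\eta\big(\psi_x^2-(|D|\psi)^2\big)dx$. For $h=(h_1,h_2)$ of frequency $k$, it gives
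\[
\mathsf B_1h=\big(ik\,e^{ix}h_2,\ -\pa_x(e^{-ix}h_1)\big).
\]
Thus $\mathbf g_+=(-t^3,0)e^{i(k+1)x}$, and
\[
\big(\mathsf M_{k+1}^{-1}\mathbf g_+,\mathbf g_+\big)=\frac{t^6(t^2+1)}{\Delta_+},\qquad\Delta_+=t^2(3t^2+2t+3),\qquad\Delta_-=-3t^4-2t^3+3t^2-2 .
\]
At a complex root of $3t^2+2t+3$ we have $t^2+1\ne0$ and $\Delta_-=6t^2-2\ne0$. So $\Gamma$ has a pole there, and it vanishes for only finitely many $k$. \qed

\begin{thebibliography}{99}\footnotesize
\bibitem{AAW} B. Akers, D. Ambrose, J. D. Wright, Gravity perturbed Crapper waves, Proc. R. Soc. A 470 (2014).
\bibitem{AB} T. Alazard, P. Baldi, Gravity capillary standing water waves, Arch. Ration. Mech. Anal. 217 (2015).
\bibitem{ASW} D. Ambrose, W. Strauss, J. D. Wright, Global bifurcation theory for periodic traveling interfacial gravity-capillary waves, Ann. Inst. H. Poincar\'e C 33 (2016).
\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, Time quasi-periodic gravity water waves in finite depth, Invent. Math. 214 (2018).
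\bibitem{BF} T. B. Benjamin, J. Feir, The disintegration of wave trains on deep water, J. Fluid Mech. 27 (1967).
\bibitem{Be} M. Berti, Long time dynamics of space periodic water waves, arXiv:2512.22115.
\bibitem{BB} M. Berti, P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential, J. Eur. Math. Soc. 15 (2013).
\bibitem{BCMV} M. Berti, L. Corsi, A. Maspero, P. Ventura, Infinitely many isolas of modulational instability for Stokes waves, arXiv:2405.05854.
\bibitem{BFM} M. Berti, L. Franzoi, A. Maspero, Traveling quasi-periodic water waves with constant vorticity, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{BMV} M. Berti, A. Maspero, P. Ventura, Full description of Benjamin--Feir instability of Stokes waves in deep water, Invent. Math. 230 (2022).
\bibitem{BM} M. Berti, R. Montalto, Quasi-periodic standing wave solutions of gravity-capillary water waves, Mem. Amer. Math. Soc. 263 (2020).
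\bibitem{Bo} J. Bourgain, Green's Function Estimates for Lattice Schr\"odinger Operators and Applications, Princeton, 2005.
\bibitem{BrM} T. Bridges, A. Mielke, A proof of the Benjamin--Feir instability, Arch. Ration. Mech. Anal. 133 (1995).
\bibitem{BT} B. Buffoni, J. Toland, Analytic Theory of Global Bifurcation, Princeton, 2003.
\bibitem{CS} G. Chen, Q. Su, Nonlinear modulational instability of the Stokes waves in 2D full water waves, arXiv:2012.15071.
\bibitem{CW} W. Craig, C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, Comm. Pure Appl. Math. 46 (1993).
\bibitem{CR} M. Crandall, P. Rabinowitz, Bifurcation, perturbation of simple eigenvalues, and linearized stability, Arch. Ration. Mech. Anal. 52 (1973).
\bibitem{Cr} G. Crapper, An exact solution for progressive capillary waves of arbitrary amplitude, J. Fluid Mech. 2 (1957).
\bibitem{FG} R. Feola, F. Giuliani, Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity, Mem. Amer. Math. Soc. 295 (2024).
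\bibitem{HM} T.-Y. Hsiao, A. Maspero, Full Benjamin--Feir instability of capillary-gravity Stokes waves in finite depth, preprint, 2025.
\bibitem{HW} T.-Y. Hsiao, X. Wang, Spectral structure of the Benjamin--Feir instability in deep-water gravity--capillary Stokes waves, arXiv:2604.16724.
\bibitem{HY} V. M. Hur, Z. Yang, Stable and unstable capillary-gravity waves, preprint.
\bibitem{IPT} G. Iooss, P. Plotnikov, J. Toland, Standing waves on an infinitely deep perfect fluid under gravity, Arch. Ration. Mech. Anal. 177 (2005).
\bibitem{Ka} T. Kato, Perturbation Theory for Linear Operators, Springer, 1966.
\bibitem{Kr} R. Kress, Linear Integral Equations, Springer, 2014.
\bibitem{Ku} S. Kuksin, Analysis of Hamiltonian PDEs, Oxford, 2000.
\bibitem{Ne} G. Nenciu, Adiabatic theory: stability of systems with increasing gaps, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 67 (1997).
\bibitem{NS} H. Q. Nguyen, W. Strauss, Proof of modulational instability of Stokes waves in deep water, Comm. Pure Appl. Math. 76 (2023).
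\bibitem{PT} P. Plotnikov, J. Toland, Nash--Moser theory for standing water waves, Arch. Ration. Mech. Anal. 159 (2001).
\bibitem{SZ} J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
\bibitem{St} G. Stokes, On the theory of oscillatory waves, Trans. Cambridge Philos. Soc. 8 (1847).
\bibitem{SW} C. Sun, E. Wahl\'en, On the spectral stability of periodic capillary-gravity waves, arXiv:2509.17534.
\bibitem{Ta} M. Taylor, Reflection of singularities of solutions to systems of differential equations, Comm. Pure Appl. Math. 28 (1975).
\bibitem{Wi} J. Wilkening, Traveling-standing water waves, Fluids 6 (2021).
\bibitem{Za} V. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).
\end{thebibliography}

\end{document}
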